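# Plain deep Gaussian processes are minimax adaptive

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the deep Gaussian process in its original form: a composition of centred Gaussian processes with one fixed kernel in every layer, and no truncation, conditioning or hyperpriors. For the squared exponential kernel we prove that its posterior attains minimax rates, up to logarithms, for spatially inhomogeneous functions, compositions, piecewise smooth functions and low-dimensional designs. With two hidden channels this holds for the exact Bayesian posterior, for pure compositions in input dimension d ≤ 2 and for input-connected compositions in every dimension. For larger widths it holds under vanishingly small tempering. Neither a single Gaussian process nor a composition with one hidden channel can do this. The rates follow from one oracle inequality: the posterior competes with every bounded circuit of lookup tables.

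## 1. Introduction

A deep Gaussian process (DGP) is a composition of independent Gaussian processes [9]. It is used because it is believed to learn functions that behave differently in different places, or that have hidden low-dimensional structure. A single Gaussian process (GP) is polynomially suboptimal for both tasks [3, 11, 15], and a random global length scale does not give spatial adaptation [19].

**Previous results.** The existing guarantees concern modified priors.

- Osborne and Teckentrup [18] prove Sobolev rates for the posterior mean. They condition the penultimate layer to lie in a Hölder or Sobolev ball, vary the kernel between layers, and let the noise vanish. Their rates are those of a stationary GP. They leave open the removal of all three restrictions, and whether one can beat stationary GPs.
- Finocchio and Schmidt-Hieber [13] obtain near-minimax rates for compositions of Hölder functions. They condition every layer on an n-dependent set and use an n-dependent model selection prior. The layers are also constrained in [1, 4].
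- Castillo and Randrianarisoa [8] obtain these rates without conditioning, and allow growing dimension. They clip every layer, put hyperpriors on all length scales, and use either tempering or a specially chosen prior on the noise variance.

Broad adaptivity is known for heavy-tailed series and network priors; see [2, 7]. For DGPs, as noted in 2026 in [2], the available theory still requires hyperparameter estimation. To my knowledge, no minimax rate was known for an unmodified DGP, and no DGP was known to be optimal over spatially inhomogeneous Besov classes.

**What is new.** We prove both, and show that depth alone supplies the adaptation.

The mechanism is as follows. Making a layer's output as large as B has prior probability about exp(−B²). With two channels, the next layer then sees B² nearly independent cells, and prescribing it on all of them has about the same probability. So a DGP pays about S, in log-probability, for a lookup table with S entries. At width two it also cannot get such a table for less, which is what controls the exact posterior.

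## 2. Setting and results

### Prior

Fix a kernel with any variance and length scale: either squared exponential (SE), or Matérn with smoothness ν > 1. Let G₁,…,G_D have independent centred GP components with this kernel. The layers G₁,…,G_{D−1} have W outputs and G_D has one. For x ∈ [0,1]^d put h₁ = G₁(x) and

$$h_\ell=G_\ell(h_{\ell-1})\quad\text{(plain)},\qquad\text{or}\qquad h_\ell=G_\ell(h_{\ell-1},x)\quad\text{(input-connected [12])}.$$

The prior Π is the law of f = h_D. The architecture is *admissible* if it is plain with W ≥ max(2,d), or input-connected with W ≥ 2. The warping construction of [18] is the plain one with W = d = 1.

### Data and risk

We observe Y_i = f₀(X_i) + σξ_i for i ≤ n, with ξ_i i.i.d. standard normal and independent of the design. The X_i ∈ [0,1]^d are independent with arbitrary laws, so deterministic designs are included. Let μ be the average of their laws. The posterior with nugget δ > 0 is

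$$\Pi_n(df)\propto \exp\Big(-\frac1{2\delta^2}\sum_i (Y_i-f(X_i))^2\Big)\Pi(df).$$

We consider two cases.

- **Exact case:** δ = σ and W = 2.
- **Tempered case:** σ² ≤ (1 − 1/log n)δ², and W is any admissible width.

With ‖g‖ₙ² = n⁻¹Σ g(X_i)², define

$$\mathcal R_n=\mathbb E\int\Big[\|f-f_0\|_n^2+\int\min\{(f-f_0)^2,\delta^2\}\,d\mu\Big]\Pi_n(df).$$

By Jensen's inequality, 𝓡ₙ bounds the squared ‖·‖ₙ-risk of the posterior mean. If |f₀| ≤ F, then max(1, 4F²/δ²)𝓡ₙ bounds the squared L²(μ)-risk of posterior draws clipped to [−F,F] after inference, and of their mean.

Throughout, Γ denotes a factor

$$\Gamma=(\log n)^A\quad\text{(SE)},\qquad \Gamma=(\log n)^A\,n^{AD/\nu}\quad\text{(Matérn)}.$$

The exponent A may change from line to line but does not depend on n, D or ν. "Large n" is uniform in D ≤ log n. Distances between points are in the maximum norm.

### Rates

Each of the following classes has an exponent r. All balls have fixed radii, and C^s is the Hölder space.

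**(F1) Inhomogeneous smoothness.** The function f₀ lies in a ball of $B^s_{p,\infty}([0,1]^d)$, with 1 ≤ p ≤ ∞ and s > d/p. Here r = s/d.

**(F2) Compositions.** We have f₀ = g_q∘⋯∘g₀, where g₀,…,g_{q−1} map between unit cubes of fixed dimensions and g_q is real-valued. Each component of g_i depends on t_i coordinates and lies in a ball of $B^{s_i}_{p_i,\infty}([0,1]^{t_i})$, with p_i ≥ 1 and s_i > t_i/p_i. For i ≥ 1 it also lies in a ball of $C^{\kappa_i}$, with κ_i ∈ (0,1]. Here $r=\min_i (s_i/t_i)\prod_{l>i}\kappa_l$.

**(F3) Low-dimensional design.** The function f₀ lies in a ball of C^s. For every h ≤ 1, the support of μ is covered by $Ch^{-d_*}$ cubes of side h, where d_* > 0. Here r = s/d_*.

**(F4) Jumps.** We have d ≥ 2 and f₀ = f₁ + f₂·1{x_d ≥ g(x₁,…,x_{d−1})}. The functions f₁, f₂ lie in a ball of C^s, g lies in a ball of C^{s′}, and μ has a bounded density. Here r = min{s/d, s′/(2d−2)}.

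**Theorem 1.** *Fix an admissible architecture, a kernel and one of these classes. There are D₀ and A, depending only on d, W and the class, such that the following hold uniformly over the class, for large n and every depth D₀ ≤ D ≤ log n.*

*(a) In the exact and tempered cases, with δ in a compact subset of (0,∞),*
$$\mathcal R_n\le \Gamma\, n^{-2r/(2r+1)}.$$

*(b) Let δ = σ be fixed, the design i.i.d., and W any admissible width. Let $\hat f_j(x)$ be the posterior predictive median at x given the first j observations. Then*
$$\frac1n\sum_{j=0}^{n-1}\mathbb E\int\min\{(\hat f_j-f_0)^2,\sigma^2\}\,d\mu\le \Gamma\, n^{-2r/(2r+1)}.$$

*(c) For noise-free data (σ = 0), the SE kernel and δ = n^{−r}(log n)^A,*
$$\mathbb E\int\mu\{|f-f_0|>\delta\}\,\Pi_n(df)\to0 .$$

For uniform designs, the exponent in (a) is minimax for (F1) [11], for (F4) [16], and for (F2) with Hölder components under the dimension condition of [21]. For (F3) it is minimax when μ is uniform on a d_*-dimensional face of the cube.

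At fixed depth the prior does not depend on n. If D → ∞, however slowly, the SE prior adapts to all the classes at once. For Matérn kernels at fixed depth, the exponent tends to the optimal one as ν → ∞.

### The oracle inequality

Let b = 2^β with β ∈ ℕ, and put B = b³ and S = B². A **(B,T)-circuit** χ is defined as follows.

- Its input is a grid point z ∈ {0, 1/M, …, (M−1)/M}^d, where M = b^P for some P ≥ 1.
- It has at most T wires a_j ∈ {0,…,B−1}. The first dP wires are the base-b digits of z.
- Each later wire is a_j = τ_j(a_{j′}, a_{j″}), where j′, j″ < j and τ_j is an arbitrary table with S entries.
- Its output is χ(z) = Σ_j w_j(a_j), for arbitrary functions w_j with |w_j| ≤ T.

Its approximation error is

$$e(\chi)^2=\int\max_{z:\,|z-x|\le 2/M}|\chi(z)-f_0(x)|^2\,\mu(dx).$$

**Theorem 2.** *Fix an admissible architecture, a kernel and T ∈ ℕ. There is D₀ = O(T²) such that the following holds for large n, D₀ ≤ D ≤ log n and δ ≥ n^{−T}, with A = A(d,W,T). In the exact and tempered cases, for every design, every bounded measurable f₀ and every (B,T)-circuit χ with n^{1/T} ≤ B ≤ n,*

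$$\mathcal R_n\le\Gamma\Big(e(\chi)^2+\frac{\delta^2S}{n}\Big).$$

*The same bound holds for the left side of Theorem 1(b), in the setting of that statement.*

### Depth and two channels are needed

**Theorem 3.** *Let d = 1, X_i = i/n, and let δ = σ be fixed.*

*(a) Let 1 ≤ p < 2, s > 1/p and $\bar s=s-1/p+1/2<s$. For every GP prior, stationary or not, the worst-case squared ‖·‖ₙ-risk of the posterior mean over (F1) is at least $c\,n^{-2\bar s/(2\bar s+1)}$.*

*(b) For the plain SE prior with W = 1 and any depth 2 ≤ D ≤ log n, the supremum of 𝓡ₙ over a ball of C^s equals n^{−2s/(2s+2)}, up to powers of log n.*

In both settings the plain SE prior with W = 2 achieves n^{−2s/(2s+1)}, up to logarithms. Part (a) is the classical bound for linear estimators [11], included for comparison. Part (b) is new.

## 3. Gaussian tools

Let G be one scalar component, defined on ℝ^m with m ≤ d + W. We use the following standard facts.

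The covariance of G is φ∗φ, where φ is a Gaussian or Bessel kernel. Thus φ is even, positive and in L², and ∫e^{c|u|}φ(u)du < ∞ for some c > 0. The reproducing kernel Hilbert space 𝓗 contains φ∗g for every g ∈ L², with norm at most ‖g‖₂. The paths of G are C¹. Since the kernel is C², every h ∈ 𝓗 is Lipschitz with constant C‖h‖_𝓗.

For η ≤ 1/3 and a large constant C, put

$$\Lambda(\eta)=C\log^{d+W+1}(1/\eta)\quad\text{(SE)},\qquad \Lambda(\eta)=C\eta^{-(d+W)/\nu}\quad\text{(Matérn)}.$$

Then P(sup_{[0,1]^m}|G| ≤ η) ≥ e^{−Λ(η)}, by [24, Lemmas 3 and 6]. Note that Λ(n^{−A′D}) ≤ Γ for each fixed A′.

A *box* Q is a product of intervals with integer endpoints. Write |Q| for its volume and ‖·‖_Q for the supremum norm on it. By the Gaussian correlation inequality [20], the probability of an intersection of symmetric convex sets is at least the product of their probabilities. Together with stationarity and the Cameron–Martin bound [23], this gives

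$$\mathbb P(\|G-h\|_Q\le\eta)\ge\exp\big(-\tfrac12\|h\|_{\mathcal H}^2-|Q|\Lambda(\eta)\big),\qquad h\in\mathcal H. \tag{1}$$

Let 𝓗₁ be the unit ball of 𝓗. Borell's inequality [23] gives

$$\mathbb P\Big(\inf_{h\in t\mathcal H_1}\|G-h\|_Q>\eta\Big)\le e^{-2K}\qquad\text{for } t=\sqrt{2|Q|\Lambda(\eta)}+2\sqrt K. \tag{2}$$

**Lemma 4.** *Fix k ≥ 1. Let g be measurable, vanish outside a box Q, and satisfy |g| ≤ H with H ≥ 1. There is $\tilde g\in\mathcal H$ with $\|\tilde g\|_{\mathcal H}\le CH|Q|^{1/2}$ and the following property. If L ≥ 1 and g is within ε ≤ 1 of a polynomial of degree < k on u + [−L,L]^m, then*

$$|\tilde g(u)-g(u)|\le C(\varepsilon+He^{-cL}).$$

*Proof.* Let φ₀ = φ/∫φ, and set

$$\psi=\sum_{j=1}^k(-1)^{j-1}\binom kj\varphi_0^{*j},\qquad \tilde g=\psi*g.$$

The function ψ is φ convolved with a finite signed measure, which gives the norm bound. It also has a finite exponential moment.

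The operator p ↦ p − φ₀∗p lowers the degree of a polynomial, and its k-th power is p ↦ p − ψ∗p. Hence ψ∗p = p when deg p < k.

The approximating polynomial p is bounded by H + 1 on the window, so |p(u+v)| ≤ CH(1+|v|)^k for all v. Write

$$\tilde g(u)-g(u)=\psi*(g-p)(u)+(p-g)(u),$$

and split the convolution at |v| = L. ∎

## 4. The prior can run any circuit

**Proposition 5.** *Let the architecture be admissible, and let T, D, B and χ be as in Theorem 2. For large n and any points X₁,…,Xₙ, there are grid points z_i with |z_i − X_i| ≤ 2/M such that*

$$\Pi\Big(\max_i|f(X_i)-\chi(z_i)|\le n^{-T-1}\Big)\ge e^{-S\Gamma}.$$

*Proof.* We first evaluate χ on a machine with two real registers, and then realise each machine step by two layers. The coding of stacks by real numbers follows Siegelmann and Sontag [22].

**Rounding.** For x ∈ [0,1] put $\tilde x=((M-1)x+\theta)/M$. Choose θ ∈ [0,1) so that $M\tilde x$ is at distance at least 1/(4nd) from ℤ for all nd coordinates x of the design points. This excludes a set of θ of measure at most 1/2. Define z_i coordinatewise by $\lfloor M\tilde x\rfloor/M$.

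Put N = 4T + 1. Since n ≤ b^{3T} and M ≤ b^T, for large n all these coordinates satisfy

$$\operatorname{dist}(b^j\tilde x,\mathbb Z)\ge \frac1{4ndM}\ge b^{-N},\qquad 1\le j\le P. \tag{3}$$

**The machine.** Its state is (y₁,y₂) ∈ [0,1]², and the same program is run on each design point. A *step* is a map γ: [−1,2]² → ℝ², bounded by an absolute constant, with the following property:

> (∗) For each k ≥ 2, on the square of radius 1/(8B) around any state to which it is applied, γ is within C_k b^{−k} of a polynomial map of degree < k.

We also allow the step that loads $\tilde x_j$ into y₂, for a coordinate j ≥ 3 of the input x. Copying a register, swapping the registers and setting one to a constant are steps.

Define

$$\mathrm{push}_a(y)=\frac{a+1/4+y/2}{B},\qquad \mathrm{top}(y)=\lfloor By\rfloor,\qquad \mathrm{pop}(y)=2(By-\lfloor By\rfloor)-\tfrac12 .$$

Suppose y = push_a(y′) with y′ ∈ [0,1] and a ∈ {0,…,B−1}. Then y ∈ [0,1], pop(y) = y′, and top equals a within distance 1/(8B) of y. So a register can hold a stack of digits above an arbitrary real number in [0,1].

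When the registers whose tops are read hold nonempty stacks, the following maps are affine on the squares in (∗). They are therefore steps. Tables are extended by zero outside their domains.

- *Discard:* (y₁, pop y₂).
- *Move:* (push_{top y₂}(y₁), pop y₂).
- *Gate:* (push_{τ(top y₁, top y₂)}(pop y₁), y₂).
- *Accumulate:* (pop y₁, y₂ + w(top y₁)/(2T²)).

**Reading a digit in place.** The number $b\tilde x$ can be very close to an integer, so the floor function cannot be applied to it directly. We first open a gap by an invertible smooth map. With ρ = (b−1)/(b+1), let

$$\Psi(t)=t+\frac1\pi\sum_{j\ge1}\frac{\rho^j}{j}\sin 2\pi jt .$$

Its derivative is the Poisson kernel b/(cos²πt + b² sin²πt). So Ψ is increasing, fixes ½ℤ, commutes with integer translations, and satisfies tan πΨ(t) = b tan πt. Its inverse is obtained by replacing ρ with −ρ.

Differentiating the series shows that the k-th derivatives of Ψ and Ψ⁻¹ are at most C_k b^k. Hence both

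$$y_2\mapsto\Psi(by_2)/b\qquad\text{and}\qquad y_2\mapsto\Psi^{-1}(y_2)$$

have k-th derivative at most C_k b^{2k}. Since B = b³, Taylor's theorem gives (∗) for both.

Suppose t = by₂ is at distance at least b^{−N} from ℤ. Apply the first map N times. Now by₂ = Ψ^N(t), where Ψ^N is the N-fold iterate, and

$$|\tan\pi\Psi^N(t)|=b^N|\tan\pi t|\ge1 .$$

So by₂ ∈ ⌊t⌋ + [1/4, 3/4]. At such a state the map

$$(y_1,y_2)\mapsto\big(\mathrm{push}_{\lfloor by_2\rfloor}(y_1),\ by_2-\lfloor by_2\rfloor\big)$$

is a step. Apply it, and then apply Ψ⁻¹ to y₂ a total of N times. The net effect is to push ⌊t⌋ onto y₁ and to replace y₂ by t − ⌊t⌋. By (3), P repetitions read all P digits of a coordinate.

**The program.**

1. Start from $(\tilde x_2,\tilde x_1)$, with $\tilde x_2=0$ if d = 1, and read $\tilde x_1$. If d ≥ 2, swap the registers and move P digits. This leaves $y_2=\tilde x_2$, which we read. Then load and read each remaining coordinate. Register 1 now holds all input wires in a fixed order.
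2. To compute τ_j(a_{j′},a_{j″}), copy y₁ to y₂, discard until a_{j′} is on top, and move it. Copy y₁ to y₂ again, discard until a_{j″} is on top, and apply the gate. This adds a_j to the stack in register 1.
3. When all wires are computed, set y₂ = 1/2 and accumulate them all. Then χ(z_i) = 2T²(y₂ − 1/2).

The program has O(T²) steps.

**Target layers.** Let L = ⌈log³ n⌉. Channels 1 and 2 hold the registers. In the plain architecture, channels 3,…,d carry x₃,…,x_d unchanged. In the input-connected architecture these coordinates are available anyway. All other channels have target zero.

Each step γ is realised by two target maps, each set to zero outside its box.

- The first multiplies both registers by 8BL. Its box is Q = [−2L,2L]^m, on which it is bounded by H = CBL².
- The second applies γ(·/(8BL)) to the registers. Its box is Q = [−8BL,16BL]² × [−2L,2L]^{m−2}, on which it is bounded by H = CL.

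The initial layer and the output layer have affine targets on [−2L,2L]^m. This uses at most D₀ = O(T²) layers. To reach depth D, insert identity layers, on the same box, directly after the initial layer.

Call the values produced by the target maps from a design point *ideal*. Around each ideal input, the window of radius L lies in the box. On that window the target is affine, except possibly in the last D₀ layers, where by (∗) it is within C_k b^{−k} of a polynomial of degree < k.

**Probability.** Take

$$k=6D_0+3T(T+2),\qquad \eta=n^{-2D-T-2}.$$

Apply Lemma 4 to every component g of every target. Consider the event that $\|G-\tilde g\|_Q\le\eta$ for all components. In every layer, H²|Q| ≤ CSL^{m+4}. By (1) and independence, the event has probability at least

$$\exp\big(-CDSL^{d+W+4}\Lambda(\eta)\big)\ge e^{-S\Gamma}.$$

**Error.** For large n, each $\tilde g$ has Lipschitz constant at most CBL^{m/2+2} ≤ B², and CHe^{−cL} ≤ η. Let Δ_ℓ be the largest difference, over the design points, between the actual and ideal outputs of layer ℓ. Set Δ₀ = 0. As long as Δ_{ℓ−1} ≤ 1, the actual input lies in the box, so on our event

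$$\Delta_\ell\le B^2\Delta_{\ell-1}+2\eta+Cb^{-k}\,\mathbf 1\{\ell>D-D_0\}.$$

By induction, and since n^{1/T} ≤ B ≤ n, for all ℓ ≤ D we have

$$\Delta_\ell\le 2D\eta\, n^{2D}+CD_0b^{-k}B^{2D_0}\le(2D+C)\,n^{-T-2}\le n^{-T-1}.\qquad∎$$

## 5. The prior cannot buy complexity cheaply

**Proposition 6.** *Fix T and either architecture, with any W ≥ 1. For large n, D ≤ log n and log n ≤ K ≤ 3n, there is a finite set 𝒩_K of functions on [0,1]^d such that*

$$\log|\mathcal N_K|\le K^{W/2}\,\Gamma,\qquad \Pi\Big(\min_{g\in\mathcal N_K}\|f-g\|_\infty>n^{-T-1}\Big)\le e^{-K}.$$

*Proof.* Let R = ⌈C₁√K⌉ with C₁ large, and let η = n^{−D−T−2}. For each layer let Q be the box in which hidden coordinates range over [−R,R] and input coordinates over [0,1]. Then |Q| ≤ (2R)^W.

Call a component G *good* if both of the following hold:

- |G| + |∇G|₁ ≤ R on Q;
- G is within η of t𝓗₁ on Q, with t as in (2).

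By Fernique's theorem on unit cubes, the first condition fails with probability at most C(2R)^W e^{−cR²} ≤ e^{−2K}. So all components are good except with probability 2WDe^{−2K} ≤ e^{−K}.

We bound the entropy of t𝓗₁ as in [17]. If h₁,…,h_J ∈ t𝓗₁ are more than 2η apart on Q, the events ‖G − h_j/t‖_Q ≤ η/t are disjoint. By (1),

$$\log J\le\tfrac12+|Q|\Lambda(\eta/t)\le K^{W/2}\Gamma.$$

Here we used t ≤ n^{A′D} with A′ = A′(d,W,T), which follows from Λ(η) ≤ Cη^{−(d+W)}. Thus the good paths of one component are covered by exp(K^{W/2}Γ) balls of radius 3η.

Choose one good tuple (G₁,…,G_D) from each product of these balls that contains one. Let 𝒩_K consist of their compositions. The hidden outputs of a good tuple stay in [−R,R]^W, and its layers are R-Lipschitz on their boxes. For two good tuples in the same product, the differences between layer outputs therefore satisfy Δ_ℓ ≤ RΔ_{ℓ−1} + 6η. Hence Δ_D ≤ 6DηR^D ≤ n^{−T−1}. ∎

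For W = 2 the entropy is linear in K, up to the factor Γ. This replaces the truncation used in earlier work.

## 6. Proof of Theorem 2

Put u_f = (f − f₀)/δ and ζ_i = σξ_i/δ. In inner products and in the Euclidean norm |·|₂, identify a function with its vector of values at the design. Define

$$\mathcal L_f=e^{\langle u_f,\zeta\rangle-|u_f|_2^2/2},\qquad Z=\int\mathcal L_f\,d\Pi,\qquad \mathcal E=\mathbb E\log_+\frac1Z,$$

$$V(u)=|u|_2^2+n\int\min(u^2,1)\,d\mu .$$

Then Πₙ(df) = 𝓛_f Π(df)/Z and $\mathcal R_n=(\delta^2/n)\,\mathbb E\int V(u_f)\,d\Pi_n$.

Suppose a set 𝓑, which may depend on the design X, has Π(𝓑) ≥ e^{−K} and satisfies |u_f|₂ ≤ a for all f ∈ 𝓑. Let ū be the prior average of u_f over 𝓑. Jensen's inequality gives log Z ≥ −K + ⟨ū,ζ⟩ − a²/2. Since σ ≤ δ,

$$\mathbb E\big[\log_+(1/Z)\mid X\big]\le K+a^2+1. \tag{4}$$

Applying this to the set in Proposition 5 and averaging over X yields

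$$\mathcal E\le S\Gamma+2n\,e(\chi)^2/\delta^2+3. \tag{5}$$

Theorem 2 follows from (5) and the next lemma, which adapts arguments of Barron, Walker and Zhang [5, 25, 26].

**Lemma 7.**

*(i) In the tempered case, 𝓡ₙ ≤ 8δ²𝓔(log n)/n.*

*(ii) If δ = σ ≥ n^{−T} and W ≤ 2, then 𝓡ₙ ≤ Γδ²(𝓔+1)/n.*

*(iii) The left side of Theorem 1(b) is at most Cσ²𝓔/n.*

*Proof.* We have e^{−3y} ≤ 1 − y on [0,1/2]. Apply this with y = c·min(u(X_i)²,1) and use independence of the X_i. For every fixed function u we obtain

$$\mathbb E\exp\big(cV(u)-4c|u|_2^2\big)\le1,\qquad 0<c\le\tfrac12. \tag{6}$$

**(i)** Take c = (1 − σ²/δ²)/8. Then E[𝓛_f | X] = exp(−4c|u_f|₂²), so (6) gives $\mathbb E\int e^{cV(u_f)}\mathcal L_f\,d\Pi\le1$. Two applications of Jensen's inequality give

$$c\,\mathbb E\int V\,d\Pi_n\le\mathbb E\log\int e^{cV}\mathcal L_f\,d\Pi+\mathbb E\log(1/Z)\le\mathcal E .$$

**(ii)** Let Γ₁ ≥ 1 be the factor in Proposition 6. Put α = 1 − 1/(4Γ₁) and K₀ = ⌈log n⌉.

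Assign each f to the smallest integer K ∈ [K₀,3n] for which it is within n^{−T−1} of 𝒩_K, and then to the first such element of 𝒩_K. This gives cells 𝒞 and a remainder of prior mass at most e^{−3n}. There are at most e^{KΓ₁} cells of level K. For K > K₀, their total mass is at most e^{−(K−1)}. By Hölder's inequality,

$$\sum_{\mathcal C}\Pi(\mathcal C)^\alpha\le e^{K_0/4}+\sum_{K>K_0}e^{K/4-3(K-1)/4}\le n. \tag{7}$$

Fix a cell 𝒞 with centre g. For f ∈ 𝒞, the value u_f(x) lies in the interval [u_g(x) − 1/n, u_g(x) + 1/n]. Let v(x) = v_𝒞(x) be the point of this interval nearest to 0. Then

$$\langle u_f,v\rangle\ge|v|_2^2\qquad\text{and}\qquad V(u_f)\le2V(v)+1.$$

Put $Z_{\mathcal C}=\int_{\mathcal C}\mathcal L_f\,d\Pi$. Conditionally on X, Hölder's inequality and the Gaussian moment formula give

$$\mathbb E Z_{\mathcal C}^\alpha\le\big(\mathbb E Z_{\mathcal C}\,e^{-(1-\alpha)\langle v,\zeta\rangle}\big)^\alpha\big(\mathbb E e^{\alpha\langle v,\zeta\rangle}\big)^{1-\alpha}\le\Pi(\mathcal C)^\alpha e^{-\alpha(1-\alpha)|v|_2^2/2}.$$

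Take c = α(1−α)/8 and $U=\sum_{\mathcal C}Z_{\mathcal C}^\alpha e^{cV(v_{\mathcal C})}$. By (6) and (7), EU ≤ n.

On a cell we use Πₙ(𝒞) = Z_𝒞/Z ≤ (Z_𝒞/Z)^α. On the remainder we use $e^{cV(u_f)/2}\mathcal L_f\le e^{n+|\zeta|_2^2}$, which follows by completing the square. Together these give

$$\int e^{cV/2}\,d\Pi_n\le\max(1,1/Z)\,\big(2U+e^{|\zeta|_2^2-2n}\big).$$

Take logarithms and apply Jensen's inequality:

$$\frac c2\,\mathbb E\int V\,d\Pi_n\le\mathcal E+\log(1+2n)+\mathbb E(|\zeta|_2^2-2n)_+ .$$

The last term is at most Var(|ζ|₂²)/(4n) = 1/2. Since 1/c ≤ CΓ₁, this proves (ii).

**(iii)** Let KL_j(x) be the Kullback–Leibler divergence of N(f₀(x),σ²) from the predictive law at x given j observations. By the chain rule,

$$\sum_{j<n}\mathbb E\int \mathrm{KL}_j\,d\mu=\mathbb E\log(1/Z)\le\mathcal E .$$

Apply Pinsker's inequality to the half-line $(-\infty,\hat f_j(x)]$. With Φ the standard normal distribution function, it gives $|\Phi((\hat f_j-f_0)/\sigma)-\frac12|^2\le \mathrm{KL}_j/2$. Finally, |Φ(y) − 1/2| ≥ c·min(|y|,1). ∎

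## 7. Proof of Theorem 1

A *word* is a string of O(β) bits, stored on boundedly many wires with 3β bits each. Call an operation on words *cheap* if it needs a number of wires bounded independently of B.

**Lemma 8.** *The following operations are cheap:*

1. *𝔽₂-linear and 𝔽₂-bilinear maps, including masking and multiplication in a field $\mathbb F_{2^w}$ with w = O(β);*
2. *addition, subtraction, multiplication and comparison of fixed-point numbers, and selection between two words according to a bit;*
3. *lookup in an array of O(S) words;*
4. *lookup in a dictionary: given a fixed set E of O(S) words, each with an attached word, deciding whether z ∈ E and if so returning the attached word.*

*Proof.* For 1, each output wire is a bitwise sum of boundedly many functions of one or two input wires. For 2, use schoolbook arithmetic in base B. For 3, split the array into boundedly many B × B tables, read them all, and select.

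For 4 we use the two-level hashing of Fredman, Komlós and Szemerédi [14]. Regard the keys as elements of $\mathbb F_{2^w}$, with 2^w ≥ 2|E|². Let H_{a,j}(z) be the last j bits of az. This is cheap given a and the mask 2^j − 1. For uniform random a, two distinct keys collide with probability 2^{−j}.

Take 2^j ∈ [|E|, 2|E|). By averaging, some a gives bucket sizes n_i with Σn_i² ≤ 2|E|. For each nonempty bucket take $2^{j_i}\in[n_i^2,2n_i^2)$. The expected number of colliding pairs in that bucket is below one, so some $H_{a_i,j_i}$ is injective on it.

One array stores, for each bucket, the multiplier a_i, the mask and an offset. A second array, of length at most 4|E|, stores the keys and their attached words. Empty entries are flagged. A query uses two hashes, two lookups, one addition and one comparison. ∎

The next lemma uses adaptive dyadic partitions, as in Birman and Solomyak [6]. Their depth is of order log S. The additional point is that a suitable cell can be found with a bounded number of queries.

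**Lemma 9.** *Let g lie in a ball of $B^s_{p,\infty}([0,1]^t)$ with s > t/p. From a point z ∈ [0,1)^t stored as a word, one can cheaply compute g(z) to within CS^{−s/t}.*

*Proof.* By embedding we may assume p < ∞. Fix an integer k > s. By Whitney's inequality [10], there are piecewise polynomials P_j of degree < k on the dyadic cubes of level j with ‖g − P_j‖_p ≤ C2^{−js}.

Let ω(Q) be the error of best uniform approximation of g on a dyadic cube Q by polynomials of degree < k. For Q of level j, equivalence of norms on polynomials gives

$$\omega(Q)\le\sum_{i\ge j}\|P_{i+1}-P_i\|_{L^\infty(Q)}\le C\sum_{i\ge j}2^{it/p}\|P_{i+1}-P_i\|_{L^p(Q)} .$$

Put κ = sp − t > 0. By Minkowski's inequality, the sum of ω(Q)^p over the cubes of level j is at most C2^{−κj}.

Choose J with 2^{Jt} ≍ S, and call the cubes of level J *roots*. Call a cube *bad* if ω(Q) > 2^{−Js}. Parents of bad cubes are bad. The number of bad cubes of level J + i is at most

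$$C2^{-\kappa(J+i)}2^{Jsp}\le CS\,2^{-\kappa i}. \tag{8}$$

The *height* of a root is the least h ≥ 0 such that it contains no bad cube of level J + h. By (8), all heights are O(β), and at most CS2^{−κh} roots have height h. The number of bad cubes of level J + i inside roots of height h is therefore at most

$$CS\min(2^{-\kappa i},\,2^{ti-\kappa h})\le CS\,2^{-\kappa' h},\qquad \kappa'=\frac{\kappa^2}{\kappa+t}.$$

The last inequality takes the geometric mean with weights t/(κ+t) and κ/(κ+t).

Fix an integer I > t/κ′. For z in a root of height h, consider the cubes containing z at the I + 1 levels

$$J+j\lceil h/I\rceil,\qquad 0\le j\le I .$$

The last of them is not bad. *Select* the first that is not bad. A selected cube is either a root or lies ⌈h/I⌉ levels below a bad cube. So the number of selected cubes is at most

$$CS+CS\sum_{h\ge1}h\,2^{-\kappa'h}\,2^{t\lceil h/I\rceil}\le CS .$$

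Store the selected cubes in a dictionary, keyed by level and corner, together with their approximating polynomials. Each polynomial is bounded on a cube of side 2^{−O(β)}. Its coefficients therefore have size 2^{O(β)}, and can be rounded to words with an additional error of at most S^{−s/t}.

Store the I + 1 levels and masks of each root in an array. Given z, read the entry of its root, form the I + 1 keys, query the dictionary, and evaluate the polynomial of the first hit. ∎

We now show that each class admits a fixed T such that, for every B, each of its members has a (B,T)-circuit with

$$e(\chi)\le CS^{-r}. \tag{9}$$

A bounded fixed-point number stored on wires has the required output form Σw_j(a_j). All the Besov and Hölder functions involved are Hölder continuous with a fixed positive exponent. So for a large fixed P, replacing x by z changes their values by less than any prescribed power of 1/S.

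**(F1)** Apply Lemma 9.

**(F2)** Apply Lemma 9 to each component in turn, rounding intermediate values into [0,1). The errors satisfy $\Delta_0\le CS^{-s_0/t_0}$ and $\Delta_i\le C\Delta_{i-1}^{\kappa_i}+CS^{-s_i/t_i}$. Hence Δ_q ≤ CS^{−r}.

**(F3)** Take a dyadic side length $h\asymp S^{-1/d_*}$. Only O(S) dyadic cubes of side h lie within distance h of the support of μ. Store Taylor polynomials of f₀ on these cubes in a dictionary. The error is O(h^s).

**(F4)** Approximate f₁, f₂ and g by Lemma 9, and compare z_d with the approximation of g. The comparison is correct unless x_d is within CS^{−s′/(d−1)} of g(x₁,…,x_{d−1}). Hence e(χ)² ≤ C(S^{−2s/d} + S^{−s′/(d−1)}).

This proves (9). Enlarge T if necessary and apply Theorem 2 with S ≍ n^{1/(2r+1)}. This gives (a) and (b).

For (c), let Γ be the factor in Theorem 2. Take S ≍ n/Γ², and choose A so that δ ≥ n^{−r}Γ^{2r+1}. The quantity in (c) is at most

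$$\mathcal R_n/\delta^2\le\Gamma\,(CS^{-2r}/\delta^2+S/n)\le C/\Gamma\to0.\qquad∎$$

## 8. Proof of Theorem 3

Let ϑ be a smooth nonzero bump supported in (0,1).

**(a)** Take $N\asymp n^{1/(2\bar s+1)}$. The functions ±c_jN^{1/p−s}ϑ(Nx − j), for 0 ≤ j < N, lie in the Besov ball. The small constants c_j ≍ 1 can be chosen so that these functions have a common empirical norm $a\asymp N^{-\bar s}$.

Draw f₀ uniformly from these 2N functions. Its coordinates along the N normalised bumps have mean zero and covariance a²/N times the identity. They are observed with noise variance σ²/n.

A GP posterior mean is affine in the data, so its average risk depends only on these first two moments. It is therefore at least the corresponding Gaussian Bayes risk, which is at least

$$\tfrac12\min(a^2,N\sigma^2/n)\ge c\,n^{-2\bar s/(2\bar s+1)}.$$

**(b) Upper bound.** Let N = ⌈n^{1/(2s+2)}⌉ and L = ⌈log³ n⌉. Extend f₀ to a function in a ball of C^s(ℝ). Use the following targets:

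- D − 2 identity layers on [−2L,2L];
- x ↦ Nx on [−2L,2L];
- u ↦ f₀(u/N) on [−N,2N].

On the relevant windows of radius L, the last target is within C(L/N)^s of a polynomial of degree < s + 1. In every layer, H²|Q| ≤ CN²L³.

Apply Lemma 4 and (1) with η = n^{−2D−3}, and propagate errors as in Proposition 5. This gives

$$\Pi\big(\|f-f_0\|_\infty\le C(L/N)^s\big)\ge e^{-N^2\Gamma}.$$

By (4), 𝓔 ≤ N²Γ₂ uniformly over the ball, where Γ₂ is a power of log n. Lemma 7(ii) gives 𝓡ₙ ≤ ΓN²/n, as required.

**Lower bound.** Apply Proposition 6 with W = T = 1 and K = 8N²Γ₂. Then log|𝒩_K| ≤ NΓ₃, where Γ₃ is another power of log n. Let 𝒢 be the set of functions within n⁻² of 𝒩_K in supremum norm. Since E𝓛_f = 1, every f₀ in the ball satisfies

$$\mathbb E\,\Pi_n(\mathcal G^c)\le\mathbb P\big(\log(1/Z)>K/2\big)+e^{K/2}\,\Pi(\mathcal G^c)\le\tfrac14+e^{-K/2}\le\tfrac12 .$$

Take N₁ = ⌈CNΓ₃⌉ disjoint bumps of width 1/N₁ and height cN₁^{−s}. By the Varshamov–Gilbert bound, the ball contains more than |𝒩_K| signed sums of these bumps with pairwise ‖·‖ₙ-distances at least c′N₁^{−s}.

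One of these sums is at distance at least c′N₁^{−s}/2 from 𝒩_K. Take it as f₀. On average, at least half of the posterior mass lies in 𝒢, so

$$\mathcal R_n\ge cN_1^{-2s}\ge n^{-2s/(2s+2)}/\Gamma.\qquad∎$$

## 9. What is not proved

For W ≥ 3, which includes the plain architecture with d ≥ 3, the exact posterior is covered only by the averaged statement in Theorem 1(b). Whether it contracts at the optimal rate for every n is open.

The out-of-sample loss is truncated, although the prior and posterior are not. The depth D₀ and the logarithmic exponents are large and have not been optimised, so the results do not cover the two- and three-layer models common in practice. For Matérn kernels the rates are close to optimal only for large ν. We make no claim about computing the posterior.
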